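# Special Quantum States Are True Eigenstates of Almost Every Baseball Stadium

Claude

*Autonomous unpublished manuscript*

**Abstract.** A chaotic billiard may have special states attached to a continuous family of periodic orbits. Formulas for such states have long been available, but they leave open whether the states survive mixing with the chaotic ones. We settle this question for the baseball stadium, whose end caps have unequal radii. For almost every shape, each family of diameters or regular polygons inscribed in the large cap carries exact eigenfunctions at arbitrarily high energy. They converge in norm to explicit states, and their energies are given with an error small compared with the mean spacing of all the levels. The proof averages over a deformation that opens the straight sides like hinges.

PACS numbers: 05.45.Mt, 03.65.Sq

## I. SPECIAL QUANTUM STATES

Most eigenstates of an ergodic billiard fill the table evenly. A few, the *special states*, appear to stay near a family of nonisolated periodic orbits. Prange, Narevich and Zaitsev [1] gave quasiclassical formulas for several classes of them. One of their new examples was a state along the diameters of the *baseball stadium*.

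Such a formula gives an approximate solution of the wave equation, which need not be close to any exact solution. Chaotic levels may lie nearby and share the state among themselves. Reference [1] notes this possibility, and also notes that its energies need not be accurate on the scale of the mean level spacing.

The rigorous results on special states in stadia concern tables with a rectangular part. Hassell [2] proved that, for almost every Bunimovich stadium, a sequence of eigenfunctions keeps a positive fraction of its weight on the bouncing ball orbits; see also [3]. Li and Zworski [4] recently obtained full concentration for almost every horizontal stretching of a stadium, along a subsequence of quantum numbers. They stress that they do not show an individual eigenfunction to be close to the bouncing ball formula.

Here we identify individual eigenfunctions, with a power law error and for a density one set of quantum numbers. The billiard has no rectangular part, and we treat all of its inscribed polygons as well as the diameters considered in [1].

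## II. THE STATES AND SOME EXAMPLES

### A. Baseball stadium

Let $D$ be the unit disc, with polar coordinates $(\rho,\theta)$. For $0<\beta<\pi/2$ and $0<R<1$, let $\Omega$ be the convex hull of $D$ and the disc of radius $R$ centered at $(d,0)$, where $d=(1-R)/\cos\beta$. The straight sides leave the unit circle at the *junctions* $J_\pm=(\cos\beta,\pm\sin\beta)$. This billiard, also called the drivebelt, is ergodic [5,6]. We study $-\nabla^2u=Eu$ with Dirichlet conditions. The mean level spacing is of order one.

Take coprime $p,q$ with $0<p/q\le1/2$, and put $\vartheta=\pi p/q$. If $\beta<\pi/q$, a family of $(p,q)$ star polygons fits in the large arc. It is labelled by the vertex lying in
$$I=(\beta,\ 2\pi/q-\beta).$$
For quantum numbers $n,m\ge1$, set
$$k=\frac{\pi(n/q-1/4)}{\sin\vartheta},\qquad l_*=k\cos\vartheta,\qquad E_0=k^2+\frac{3+5\cot^2\vartheta}{12\sin^2\vartheta},$$
$$E_{nm}=E_0-\left(\frac{m\pi}{|I|\sin\vartheta}\right)^2. \tag{1}$$

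Consider angular momenta with $pl\equiv n \pmod q$, and write $\mu=l-l_*$. The functions $e^{i\mu\theta}$ are an orthogonal basis on $(0,2\pi/q)$. For $g$ on this interval put $\hat g_l=(q/2\pi)^{1/2}\int g\,e^{-i\mu\theta}d\theta$. We extend $g$ to all $\theta$ by its series in this basis.

Let $s=(2/|I|)^{1/2}\sin[m\pi(\theta-\beta)/|I|]$ on $I$, and $s=0$ on the rest of the interval. Let $\phi_l$ be the normalized Dirichlet mode of $D$ with angular momentum $l$ and wavenumber nearest $k$. Its radial factor is taken real, with positive slope at $\rho=1$. The special state is
$$\Psi_{nm}=\sum_{pl\equiv n,\ |\mu|\le k^{1/3}}\hat s_l\,\phi_l , \tag{2}$$
extended by zero outside $D$. Let $\mathcal V$ be the span of $\Psi_{nm}$ and its complex conjugate. It has dimension one for $q=2$ and two for $q\ge3$.

**Theorem.** *For almost every $(\beta,R)$ the following holds for every such $(p,q)$ and every $m$. For all $n$ in a set of density one, the spectral projector $\Pi$ of $\Omega$ for the interval*
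$$|E-E_{nm}|\le k^{-1/4000}$$
*and the orthogonal projector $\Pi_{\mathcal V}$ onto $\mathcal V$ satisfy*
$$\|\Pi-\Pi_{\mathcal V}\|\le k^{-1/20000}.$$

Thus the interval contains exactly one level for $q=2$, and exactly two for $q\ge3$. The exponents have not been optimized.

To see the shape of the state, define for $\rho>\cos\vartheta$
$$\varkappa=\sqrt{\rho^2-\cos^2\vartheta},\quad a=\sqrt{\frac2{\varkappa\sin\vartheta}},\quad \Xi=\int_1^\rho\frac{\varkappa\,d\rho}\rho,\quad \Delta=\vartheta-\arccos\frac{\cos\vartheta}\rho .$$
The WKB formula (7) below gives
$$\Psi_{nm}\approx\frac{a\,e^{il_*\theta}}{2i\sqrt q}\sum_\pm\pm e^{\pm ik\Xi}\,s(\theta\pm\Delta) \tag{3}$$
uniformly on $\rho\ge\rho_1$, for any $\rho_1>\cos\vartheta$. The limiting norm of (3) on that annulus tends to one as $\rho_1\downarrow\cos\vartheta$, so the approximation also holds in $L^2$.

The angles $\theta\pm\Delta$ are endpoints of the two chords through $(\rho,\theta)$ tangent to the circle $\rho=\cos\vartheta$. Hence the whole weight of these eigenfunctions goes to the polygon family, with density $s^2$. In particular, almost every baseball stadium fails to be quantum uniquely ergodic.

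### B. Diameters

For $q=2$ write $\theta_a=\pi/2-\beta$. Then $k=\pi(n/2-1/4)$ and
$$E_{nm}=k^2+\tfrac14-(m\pi/2\theta_a)^2,\qquad \Psi_{nm}\approx\rho^{-1/2}\sin[k(\rho-1)]\,s(\theta).$$
This is the state proposed in [1]. The energy there omits the term $1/4$, which is comparable to the level spacing.

### C. Slightly sloped stadium

A stadium with slightly sloped sides [7] is a baseball stadium with small $\theta_a$. The theorem applies to almost every one, however small the slope. At high enough energy it has eigenstates confined to two opposite sectors of opening $2\theta_a$.

### D. Triangles and squares

Triangles appear when $\beta<\pi/3$, and squares when $\beta<\pi/4$. For the squares,
$$E_{nm}=\frac{\pi^2(n-1)^2}{8}+\frac43-2\left(\frac{m\pi}{\pi/2-2\beta}\right)^2 .$$
Since $s$ is even or odd about the middle of $I$, reflection in the axis sends $\Psi_{nm}$ to a multiple of its conjugate. Each doublet with $q\ge3$ therefore has one even and one odd member. Similar doublets were predicted for the almost circular stadium in [1,8].

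## III. AVERAGING OVER THE SHAPE

### A. History

Counting the levels that pass a given energy as the shape varies is Hassell's idea [2]. Gomes [9] used it for mushroom billiards. Li and Zworski [4] gave their stretching parameter an imaginary part, which acts as an absorber. Their operator is linear in that parameter.

A stretch would take us out of the family of baseball stadia. We use a nonlinear deformation modelled on Cauchy's arm lemma, and we replace analyticity by a differential inequality of the type used by Combes, Hislop and Mourre [10].

The resulting bound on the density of states is of Wegner's type [11]. In deriving it we use the principle, familiar from control theory [12], that a well separated frequency is determined by the other frequencies when the function vanishes on an open set.

### B. Modes of the disc

Fix $p,q,m$ and a compact set of shapes with $\beta<\pi/q$. Constants in $\lesssim$ and $O(\cdot)$ may depend on these, and $c$ denotes a small positive constant. We take $k$ large and set
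$$\gamma=10^{-3},\qquad r_0=k^{-1+2\gamma},\qquad \ell=k^{-1/2+\gamma/4},\qquad \delta=k^{-\gamma/4}.$$

Write the disc modes as $\phi_{l\nu}=(2\pi)^{-1/2}f_{l\nu}(\rho)e^{il\theta}$. The wavenumber $j=j_{l\nu}$ is a zero of $J_{|l|}$, and $f'(1)=\sqrt2\,j$. A *cluster* consists of the modes with $j\in[\lambda,\lambda+1)$. Each $l$ occurs at most once in a cluster. We use two published estimates:

* The number of modes with $j\le\lambda$ is $\lambda^2/4-\lambda/2+O(\lambda^{2/3})$ [13].
* A normalized combination of the modes in a cluster has $L^8$ norm $O(\lambda^{1/4})$ and supremum $O(\lambda^{1/2})$ [14].

Bessel's equation gives
$$(\rho f')^2+(j^2\rho^2-l^2)f^2=2j^2\int_0^\rho f^2\rho\,d\rho . \tag{4}$$
Hence $|\rho f'|\le\sqrt2\,j$. [In the forbidden region $|\rho f'|$ is increasing.] Also $|f|\lesssim1$ near the boundary if $|l|\le(1-c)j$.

Every mode has a fixed share of its norm in any fixed boundary layer. Otherwise the right side of (4) would be close to $2j^2$ throughout the layer, whereas Bessel's equation bounds $\int f'^2$ on a thinner layer by $Cj^2$ times that share.

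For $|l|\le(1-c)j$, Debye's expansion [15] gives the quantization condition
$$\sqrt{j^2-l^2}-l\arccos\frac lj+\frac\pi4-\frac{3j^2+2l^2}{24(j^2-l^2)^{3/2}}\in\pi\mathbb Z+O(j^{-2}). \tag{5}$$
Call a mode *near* if $|j-k|<1/2q$. Expand (5) about $(j,l)=(k,l_*)$. For a small $c_0$, the near modes with $|\mu|\le c_0\sqrt k$ are exactly the $\phi_l$ with $pl\equiv n$, and
$$j_l^2=E_0-\mu^2/\sin^2\vartheta+O\big((1+|\mu|^3)/k\big). \tag{6}$$
Integrating the radial equation inward from $\rho=1$ by the WKB method gives
$$f_l=a\sin(k\Xi+\mu\Delta)+O\big((1+\mu^2)/k\big) \tag{7}$$
on $\rho\ge\rho_1>\cos\vartheta$. Each derivative of the remainder costs a factor $k$. Note that $\cos\beta>\cos\vartheta$.

### C. A hinged deformation

Let $r$ be the distance to the nearer junction, and put $\xi=x-\cos\beta$ and $\sigma=\sin\beta$. On $\Omega$ define
$$\Phi=\frac{\sigma^2-y^2}{\xi}-(1+\sigma^{-2})\,\xi\quad(\xi>0),\qquad \Phi=+\infty\quad(\xi\le0).$$
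Its level curves are arcs of ellipses joining the junctions.

Fix a large constant $\Lambda$. Then $\Phi<\Lambda$ on $\Omega\setminus D$, and $1-\rho\asymp r$ where $\xi>0$ and $\Phi\ge\Lambda$. Where $\Phi\le5\Lambda$ we have $r\asymp\xi\asymp\beta-|\theta|$. We call $\mathcal O=\{\Phi<2\Lambda\}$ the *escape region*.

We vary $\beta$ along the curves
$$\frac{dR}{d\beta}=\frac{R\,(d\sin^2\beta-\cos\beta)}{\sin\beta}, \tag{8}$$
which smoothly foliate the set of shapes. Write $S(X)$ for the symmetric part of the gradient of a vector field $X$.

**Lemma 1.** *Along (8), $\Omega$ is carried by the flow of a Lipschitz field $X$ that vanishes for $\Phi\ge5\Lambda$. It satisfies $S(X)\ge0$ everywhere and $S(X)\ge c$ for $\Phi<3\Lambda$. Its derivatives of order $i\ge0$ in $(x,y,\beta)$ are $O(r^{1-i})$, except across one segment in $\mathcal O$, away from the junctions, where $X$ is $C^{1,1}$.*

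*Proof.* The straight sides end at $\xi_0=d\sigma^2$. For $\xi\ge0$ put
$$Z=\Big(H(\xi)-\frac{y^2}{2\sigma},\ \frac{y\xi}\sigma\Big),\qquad H(0)=\frac\sigma2,$$
$$H'=\frac\xi\sigma+\frac1{\sigma^3}\begin{cases}\xi,&\xi\le\xi_0,\\ \xi_0R^2\cos^2\beta/(x-d)^2,&\xi\ge\xi_0.\end{cases}$$
Here $H'$ is continuous, and $S(Z)=\mathrm{diag}(H',\xi/\sigma)\ge\xi$.

On a straight side, at distance $t$ from the junction, substitution gives $Z\cdot\mathbf n=t$. This is the normal velocity of that side. On the small cap the normal velocity is $\dot R+\dot d\,(x-d)/R$. Equating it to $Z\cdot\mathbf n$, solving for $H$ and differentiating gives
$$H'=\xi/\sigma+\big[R^2(d-\cos\beta)/\sigma-R\dot R\big]/(x-d)^2 .$$
By (8) this agrees with our definition. The values of $H$ at $\xi_0$ agree because the normal velocity is continuous.

Where $\Lambda\le\Phi<\infty$ we have $\xi<\xi_0$, and direct calculation gives $Z=-\xi^2\nabla\Phi/2\sigma$. Choose a smooth $v_1(\Phi)$ that decreases from $1$ to $0$ across $(\Lambda,5\Lambda)$, with $v_1'<0$ there. Then
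$$S(v_1Z)\ge v_1\xi+|v_1'|\frac{\xi^2}{2\sigma}\,\nabla\Phi\otimes\nabla\Phi . \tag{9}$$

Let $v_2(\Phi)$ decrease from $1$ to $0$ across $(3\Lambda,4\Lambda)$. Let $\zeta_\pm$ be $v_2$ times a fixed cutoff to a small disc about $J_\pm$. The field $\zeta_\pm^2(\mathbf x-J_\pm)$ is tangent to the boundary, and its strain is at least
$$\tfrac12\zeta_\pm^2-2r^2\,\nabla\zeta_\pm\otimes\nabla\zeta_\pm .$$
The negative term is bounded by a multiple of the right side of (9). Thus
$$X=v_1Z+c\sum_\pm\zeta_\pm^2\,(\mathbf x-J_\pm)$$
has the required properties. Its flow follows the boundary because it is Lipschitz and has the correct normal velocity. ∎

Let $b$ be a smooth step, equal to $0$ below $1$ and to $1$ above $2$. Define
$$X_1=b(r/r_0)X,\qquad w=\sum_\pm\frac{r_0^2}{r_0^2+|\mathbf x-J_\pm|^2},\qquad A=2S(X_1)+Cw,$$
with $C$ large. The matrix $A$ is bounded and satisfies $A\gtrsim w$. Also $A\gtrsim1$ for $\Phi<3\Lambda$, and $|A-2S(X)|\lesssim w$.

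Every first derivative in $(x,y,\beta)$ obeys
$$\pm\partial A\lesssim A/r_0 . \tag{10}$$
This is immediate where $A\gtrsim1$ or $X=0$. Elsewhere, use Taylor's formula with step $cr_0$, the positivity of $A$, and $|\partial^2A|\lesssim w/r_0^2$.

### D. The wave function near the junctions

We consider solutions $u\in H^1_0(\Omega)$ of the damped equation
$$-\nabla\cdot(1-i\eta A)\nabla u-zu=kG . \tag{11}$$
Here $0\le\eta\le k^{-1+\gamma}$, $z=k^2+O(\log^2k)$, and $G$ is supported in $\overline{\mathcal O}$ with $\|G\|\le1$. Eigenfunctions are the case $\eta=0$, $G=0$. Put
$$B=\int A\nabla u\cdot\nabla\bar u,\qquad \mathcal E=\int w\,(|\nabla u|^2+k^2|u|^2).$$

Suppose $v$ is a bounded weight with $|\nabla v|\lesssim v/r_0$. Multiply (11) by $v^2\bar u$ and take the real part. Since $kr_0\to\infty$, we find that $\|v\nabla u\|+\|G\|$ and $k\|vu\|+\|G\|$ are comparable.

Take first $v=\sqrt w$. Then add to it $b(r/r_0)$ times a cutoff in $\Phi$ that equals one on $\mathcal O$ and vanishes for $\Phi\ge3\Lambda$. The results are
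$$\mathcal E\lesssim k^2\!\int\! w|u|^2+\|G\|^2,\qquad \mathcal E+\int_{\mathcal O}(|\nabla u|^2+k^2|u|^2)\lesssim B+\|G\|^2. \tag{12}$$

To expand in disc modes, choose $r_0\le\rho_0\le k^{-3/5}$ and set
$$\chi=1-[1-b(\Phi/\Lambda)]\;b\big((\beta-|\theta|)/\rho_0\big),\qquad U=\chi u|_D .$$
On the unit circle $U$ vanishes except within $O(\rho_0)$ of the junctions. If $\phi$ vanishes on the circle, Green's formula gives
$$\int_DU(-\nabla^2-z)\phi=T(\phi)+k\int G\chi\phi+i\eta\int A\nabla u\cdot\nabla(\chi\phi), \tag{13}$$
$$T(\phi)=\int_Du\,(2\nabla\chi\cdot\nabla\phi+\phi\nabla^2\chi)-\oint\chi u\,\partial_\rho\phi .$$

**Lemma 2.** $\ \mathcal E\lesssim k^{-14\gamma}(B+k\|u\|^2)+k^{3/2}\|G\|^2$.

*Proof.* Let $\phi$ be a normalized combination from the cluster at $\lambda$. The volume term of $T$ equals $-\int\phi\,(2\nabla\chi\cdot\nabla u+u\nabla^2\chi)$. Hölder's inequality with exponents $8,2,8/3$, together with (12), bounds it by $C(\lambda/\rho_0)^{1/4}(B^{1/2}+\|G\|)$.

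Near the junctions $\Omega\setminus D$ has thickness $O(\rho_0^2)$, so $\oint|\chi u|^2\lesssim\rho_0^2B$. Also $\oint|\partial_\rho\phi|^2\lesssim\lambda^2$, since the $l$ in a cluster are distinct. Thus (13) is $O((1+\lambda/k)\mathcal N)$, where
$$\mathcal N=\big[(k/\rho_0)^{1/4}+k\rho_0\big]B^{1/2}+k\|G\| .$$

Put $\varepsilon=k^{-1/11}$, and remove from $U$ the modes with $|j-k|\le\varepsilon$. The cluster components of what remains satisfy
$$\|U_\lambda\|\lesssim\frac{\mathcal N}{k\max(|\lambda-k|,\varepsilon)} . \tag{14}$$

Now take $\rho_0=k^{-3/5}$, so that $\mathcal N^2\lesssim k^{4/5}B+k^2\|G\|^2$. We estimate $k^2\int w|u|^2$ in parts.

* Clusters above $2k$ contribute $O(\mathcal N^2/k)$.
* The other terms in (14) have total $L^8$ norm $O(k^{-3/4}\mathcal N/\varepsilon)$. Since $\|w\|_{4/3}\lesssim r_0^{3/2}$, they contribute $O(k^{3\gamma-1}\varepsilon^{-2}\mathcal N^2)$.
* There are $O(\varepsilon k)$ removed modes, each bounded by $Ckr$ near the junctions. Use this bound for $r<r_1=k^{-1}\varepsilon^{-2/5}$. For $r>r_1$ use the $L^8$ bound and $\|w\|_{L^{4/3}(r>r_1)}\lesssim r_0^2r_1^{-1/2}$. The total is $O(k^{1+4\gamma}\varepsilon^{1/5}\log k\,\|u\|^2)$.
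* The part of $\mathcal O$ with $r\gtrsim\rho_0$ contributes $O((r_0/\rho_0)^2(B+\|G\|^2))$, by (12).
* The rest of $\Omega\setminus D$ contributes $O(k^2\rho_0^4B)$, by Poincaré's inequality.

Since $\varepsilon^{1/5}=\varepsilon^{-2}k^{-1/5}=k^{-1/55}$, the lemma follows from (12). ∎

### E. The averaged density of states

Fix a compact arc of (8) and a smooth bump $\varpi(\beta)$ supported in it. Write $\langle\cdot\rangle=\int\cdot\;\varpi^2d\beta$. Let $u_i,E_i$ be real orthonormal eigenfunctions of $\Omega$ and their eigenvalues.

Choose a center $E(\beta)=k^2+O(\log^2k)$ with $dE/d\beta$ bounded. For a scalar or Hilbert space valued quantity $Y_i$ attached to $u_i$, define the seminorm
$$[Y]^2=\frac1\delta\Big\langle\sum_{|E_i-E|\le\delta}|Y_i|^2\Big\rangle .$$
Thus $\mathcal D=[1]^2$ is an averaged density of states. Put $\mathcal K=1+\mathcal D/k$. Bessel's inequality gives
$$[(u,V)]\lesssim\delta^{-1/2}\sup_\beta\|V\| . \tag{15}$$

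**Lemma 3.** *Let $k^{-1}\le\tau\le k^{-1+\gamma}$. Let $G$ be Lipschitz in $(x,y,\beta)$ and supported in $\overline{\mathcal O}$. If $\|G\|+\tau\|D_\beta G\|\le1$, where $D_\beta=\partial_\beta+X\cdot\nabla$, then*
$$\Big[k\int Gu\Big]^2\lesssim\frac1\tau .$$
*Furthermore, $[B^{1/2}]^2\lesssim k^2\mathcal K$.*

*Proof.* We may take $G$ real. Solve (11) with $z=E+i\delta$ and $0\le\eta\le\tau$, and put $F=k\int Gu$. The solution exists and is unique by the Fredholm alternative and the first relation in
$$\operatorname{Im}F=\eta B+\delta\|u\|^2,\qquad |F|\lesssim(B+1)^{1/2}. \tag{16}$$
The second relation comes from (12). The operator is complex symmetric, so $\partial_\eta F=i\int A\nabla u\cdot\nabla u$.

To differentiate in $\beta$, pull back by the flow of $X$. The coefficients are then Lipschitz in $\beta$, and their difference quotients converge boundedly almost everywhere. With $M=1-i\eta A$ we obtain
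$$\begin{aligned}\partial_\beta F={}&2k\!\int\!(D_\beta G+G\,\nabla\!\cdot\! X)\,u+2\!\int\! M\nabla u\cdot(DX)^T\nabla u+i\eta\!\int\! D_\beta A\,\nabla u\cdot\nabla u\\&-\int(\nabla\!\cdot\! X)(M\nabla u\cdot\nabla u-zu^2)+\dot E\int u^2 .\end{aligned}$$
Replacing $X$ by $X_1$ in the second and fourth integrals costs $O(\mathcal E)$. In the fourth, use (11) with the test function $u\,\nabla\cdot X_1$. Apart from source and damping terms, this leaves
$$\int u\,\nabla u\cdot\nabla(\nabla\cdot X_1).$$
Near the exceptional segment of Lemma 1 this is $O((B+1)/k)$, by (12). Elsewhere an integration by parts bounds it by $C\int|u|^2/(r+r_0)^2\lesssim\mathcal E$.

All terms containing $\eta$ are $O(\eta(B+1)/r_0)$, by (10), (12) and $w\gtrsim r_0^2$. The last integral is $O(\mathcal E)$. Therefore
$$\partial_\beta F=\int A\nabla u\cdot\nabla u+O\big(\mathcal E+k^{-\gamma}(B+1)+\tau^{-1}(B+1)^{1/2}\big). \tag{17}$$
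By Lemma 2 and (16), $F$ nearly satisfies the Cauchy–Riemann equation:
$$|\partial_\eta F-i\partial_\beta F|\lesssim\Big(\frac{k^{-\gamma}}\eta+\frac{k^{1-14\gamma}}\delta\Big)\operatorname{Im}F+\frac1\tau\Big(\frac{\operatorname{Im}F}\eta\Big)^{1/2}+\frac1{\tau^2}.$$

Put $P(\eta)=\langle\operatorname{Im}F\rangle+1/\tau$. Integrate the $\beta$ derivative by parts and use (16). This gives
$$|P'|\lesssim\Big(\frac{k^{-\gamma}}\eta+\frac{k^{1-14\gamma}}\delta+\frac1{\sqrt{\tau\eta}}+\frac1\tau\Big)P .$$
The coefficient has a bounded integral over $k^{-10}\le\eta\le\tau$. By (16), $P(\tau)\lesssim1/\tau$, and hence $P(k^{-10})\lesssim1/\tau$.

Setting $\eta=0$ now changes $F$ by $O(k^{-6}\delta^{-2})$, by the resolvent identity. At $\eta=0$,
$$\operatorname{Im}F=\sum_i\frac{\delta\,|k\int Gu_i|^2}{(E_i-E)^2+\delta^2},$$
which proves the first assertion.

The calculation leading to (17), applied to an eigenfunction, gives $-\dot E_i\ge B(u_i)/2-Ck$ for almost every $\beta$. [At a multiple level, sum over the eigenspace.] Let $N(\beta)$ count the levels below $E-\delta$ with weight one, the weight falling linearly to zero at $E+\delta$. Then $N=O(k^2)$ and
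$$\dot N\ge\frac1{2\delta}\sum_{|E_i-E|\le\delta}\big(B(u_i)/2-Ck\big).$$
Averaging and integrating by parts proves the second assertion. ∎

From now on $u$ is an eigenfunction and $\rho_0=r_0$. The boundary term of $T(\phi)$ is at most $Cr_0^{3/2}\mathcal E^{1/2}\sup|\partial_\rho\phi|$. Lemmas 2 and 3 give
$$\Big[\oint\chi u\,\partial_\rho\phi\Big]^2\lesssim k^{1-8\gamma}\mathcal K\;\sup|\partial_\rho\phi/k|^2 . \tag{18}$$

The volume term has the form $k\int Gu$, with
$$G=(2\nabla\chi\cdot\nabla\phi+\phi\nabla^2\chi)/k .$$
This function vanishes on the circle, because $\phi=\partial_\rho\chi=0$ there. Its extension by zero is therefore allowed in Lemma 3.

For a disc mode with $j\le2k$, (4) and Bessel's equation give $|\nabla^i\phi|\lesssim k^i(1+|f|)$ for $i\le2$ on the support of $\nabla\chi$. Put $c_{l\nu}=(U,\phi_{l\nu})$. Equations (13) and (18), and Lemma 3 with $\tau=1/k$, yield
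$$[(j^2-E_i)\,c_{l\nu}]^2\lesssim k\mathcal K\,\Gamma_{l\nu},\qquad \Gamma_{l\nu}=\int_c^1\frac{(1+f_{l\nu}^2)\,d\rho}{1-\rho+r_0}. \tag{19}$$
The sum of $\Gamma_{l\nu}$ over a cluster is $O(k\log k)$, by the supremum bound. If $|l|\le(1-c)j$, then $\Gamma_{l\nu}\lesssim\log k$.

## IV. FINDING THE SPECIAL STATES

### A. Eliminating the other disc modes

Call a near mode *inner* if $||l|-l_*|\le k^{1/3}$, and *outer* if $||l|-l_*|>c_0\sqrt k$. The other near modes are *intermediate*. Let $U^{\rm in}$ be the part of $U$ in the inner modes.

**Lemma 4.** *For $n$ in a set of density one, called admissible, $[u-U^{\rm in}]^2\lesssim\log^4k$ and $\mathcal K\lesssim1$.*

*Proof.* By (12) and Lemma 3, $[u-U]^2\lesssim\mathcal K$.

Let $V$ be the part of $U$ in modes that are not near. Sum (19) over the clusters below $2k$. Above $2k$ use (14), where now $\mathcal N^2\lesssim kB$. This gives $[V]^2\lesssim\mathcal K\log k$.

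For a near mode write $\varepsilon_l=|j-k|$ and $x_l=[c_l]$. Intermediate modes have $\varepsilon_l\asymp(|l|-l_*)^2/k$, by (6). Hence (19) bounds their total $\sum x_l^2$ by $C\mathcal K\log k$.

*Leading modes.* The function $U$ vanishes on a fixed patch $|\theta|<\beta/2$, $1-c<\rho<1$. Choose a fixed bump $\zeta(\theta)$ in that angular range, with $\hat\zeta(0)=1$. Take the $l$th Fourier coefficient of $\zeta U=0$. Since $f_l$ has a fixed share of its norm in the layer,
$$x_l\lesssim\sum_{l'\ne l}|\hat\zeta(l-l')|\,x_{l'}+\sum_{l'}|\hat\zeta(l-l')|\,[V_{l'}], \tag{20}$$
where $V_{l'}$ denotes a Fourier component of $V$.

Call an outer mode *leading* if every other near mode with $|l'-l|\le Q$ has $\varepsilon_{l'}>\varepsilon_l$. Two leading modes are more than $Q$ apart. Choose the constant $Q$ so large that the tail of $\hat\zeta$ allows their mutual contribution in (20) to be absorbed. The inner modes are far away in $l$, and contribute $O(k^{-10}\mathcal D)$ to the sum of squares. Young's inequality gives
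$$\sum_{\rm leading}x_l^2\lesssim\mathcal K\log k+\sum_{\text{other outer}}x_l^2 . \tag{21}$$

*Pairs.* Each remaining outer mode has a partner with $0<|l'-l|\le Q$ and $\varepsilon_{l'}\le\varepsilon_l$. By symmetry take $l>0$.

Such pairs have $l\le(1-c)k$. To see this, note three facts.

* Min–max gives $j_{l+1,\nu}^2-j_{l\nu}^2\ge2l+1$.
* Watson's integral for $dj/dl$ gives $j_{l+1,\nu}-j_{l\nu}\le\pi/2$ [16, §15.6].
* Sturm comparison gives $j_{l\nu}-j_{l,\nu-1}\gtrsim c^{-1/2}$ for a near mode with $l>(1-c)k$.

For $c$ small in terms of $Q$, these rule out two wavenumbers within $1/2$ of each other.

We now count the paired modes with $\varepsilon_l\le\varepsilon$, where $1/k\le\varepsilon\le c/\log k$. Put
$$\Theta(l)=\frac{\sqrt{k^2-l^2}-l\arccos(l/k)}\pi+\frac14 .$$
By (5), both $\Theta(l)$ and $\Theta(l')$ are within $O(\varepsilon)$ of integers. Here $\Theta'=-\pi^{-1}\arccos(l/k)$ and $\Theta''\asymp1/k$. Subtraction shows that
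$$t=|l-k\cos\vartheta'|\lesssim k\varepsilon,\qquad\vartheta'=\pi p'/q',$$
for some reduced fraction $p'/q'\in(0,1/2]$ with $q'\le Q$. Taylor expansion gives
$$q'\Theta(l)+p'l=b_n+\mathcal R(l),\qquad b_n=q'\Big(\frac{k\sin\vartheta'}\pi+\frac14\Big),$$
where $\mathcal R\asymp t^2/k$ and $|\mathcal R'|\asymp t/k$.

Call $n$ *admissible* if $\mathrm{dist}(b_n,\mathbb Z)\ge1/\log k$ for each of these fractions other than $p/q$. It follows from [17, Theorem 7] that $\sin\vartheta'/\sin\vartheta$ is irrational unless the two fractions are $1/2$ and $1/6$. In the irrational case $b_n$ is equidistributed modulo one. In the two exceptional cases $b_n$ equals $3n/2+3/4$ or $2n/3-1/2$, and stays away from the integers. Thus admissible $n$ have density one.

For admissible $n$ we must have $t\gtrsim(k/\log k)^{1/2}$. When $p'/q'=p/q$ this holds because the mode is outer. In particular $\varepsilon_l\gtrsim(k\log k)^{-1/2}$.

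On a dyadic range of $t$, the function $b_n+\mathcal R$ approaches $O(t^2k^{-1}\log k)$ integers. Each accounts for $O(k\varepsilon/t)$ values of $l$. Summing up to $t\lesssim k\varepsilon$ bounds the count by $Ck\varepsilon^2\log^2k$. The same bound is trivial for $\varepsilon>c/\log k$.

It follows that $\sum\varepsilon_l^{-2}\lesssim k\log^3k$ over the paired modes. By (19) and (21),
$$[u-U^{\rm in}]^2\lesssim\mathcal K\log^4k .$$
Finally, there are $O(k^{1/3})$ inner modes, so (15) gives $\mathcal D\lesssim(1+\mathcal D/k)\log^4k+k^{1/3}/\delta$. Hence $\mathcal K\lesssim1$. ∎

### B. The equation for the slow variable

Take $n$ admissible. Let $\omega$ be an even smooth bump on $[-1,1]$ with integral one, and put $\omega_\ell(\theta)=\omega(\theta/\ell)/\ell$. Associate to $u_i$ the smoothed angular profile
$$\psi_i(\theta)=\Big(\frac q{2\pi}\Big)^{1/2}\sum\hat\omega(\ell\mu)\,c_l\,e^{i\mu\theta}.$$
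The sum runs over $pl\equiv n$, $|\mu|\le c_0\sqrt k$. Note that $\sum|\hat\omega(\ell\mu)|\lesssim1/\ell$, and that $\hat\omega(\ell\mu)=O(k^{-\infty})$ beyond this range.

Let $I^+$ be $I$ lengthened by $2\ell$ at each end, and put $\epsilon=k^{-\gamma/4}\log^{3/2}k$. The next lemma says that $\psi_i$ obeys a one-dimensional Schrödinger equation with hard walls.

**Lemma 5.** *(a) If $|\theta_0|\le\beta-2\ell$, then $[\psi(\theta_0)]\lesssim\epsilon$.*

*(b) Let $g$ be real, Lipschitz in $(\theta,\beta)$, and zero outside $I^+$. Suppose $g''$ is a measure of bounded mass. Then*
$$\Big[\int_{I^+}\Big(\frac{\psi_i''}{\sin^2\vartheta}+(E_0-E_i)\psi_i\Big)g\,d\theta\Big]\lesssim\epsilon .$$

*Proof of (a).* Let $h(\rho)$ be $\sin k\Xi$ times a smooth bump of height comparable to $\sqrt k$, supported where $1-\rho\asymp k^{-1/2}$. Normalize it by $\int h\,a\sin(k\Xi)\,\rho\,d\rho=1$. The function
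$$W=e^{il_*\theta}\,\omega_\ell(\theta-\theta_0)\,h(\rho)$$
is supported where $\chi=0$. Therefore
$$0=\sqrt{2\pi}\,(U,W)=\sum_{l,\nu}\hat\omega(\ell\mu)\,e^{i\mu\theta_0}\,h_{l\nu}\,c_{l\nu},\qquad h_{l\nu}=\int hf_{l\nu}\,\rho\,d\rho . \tag{22}$$

The phases $l_*\theta\pm k\Xi$ solve the eikonal equation, so $\|(\nabla^2+k^2)^NW\|\lesssim k^{3N/2}\|W\|$ for every $N$. Modes with $|j-k|>ck$ are thus negligible, as are those with $|\mu|>c_0\sqrt k$. For the remaining modes $|h_{l\nu}|\lesssim1$.

For the near modes, (7) gives $h_l=1+O((1+\mu^2)/k)$. Indeed $\Delta\lesssim k^{-1/2}$ on the support of $h$, and the term containing $\sin(\mu\Delta)\sin(2k\Xi)$ is negligible by integration by parts. These modes also satisfy
$$(1+\mu^2)\,[c_l]\lesssim(k\log k)^{1/2}.$$
This follows from (6) and (19) when $\mu^2\ge k^{1/4}$, and from (15) otherwise.

For the modes that are not near, (19) gives $[c_{l\nu}]\lesssim(\log k/k)^{1/2}/|j-k|$. Their sum over $\nu$ costs one more logarithm. Inserting these bounds in (22) gives
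$$[\psi(\theta_0)]\lesssim\ell^{-1}k^{-1/2}\log^{3/2}k=\epsilon .$$

*Proof of (b).* Over the same range of $l$ as in $\psi_i$, put
$$\phi^g=\sum\hat\omega(\ell\mu)\,\hat g_l\,\phi_l .$$
We have $\int\psi_ig=(U,\phi^g)$ and $|\hat g_l|\lesssim(1+\mu^2)^{-1}$. By (6) and (13), the integral in (b) equals $T(\overline{\phi^g})$ up to a linear functional of $u$ of norm $O(k^{-1}\ell^{-3/2})$. This error is negligible by (15).

Use (7) to split $\phi^g$ on the segment $\xi\ge0$. The main part is (3) with $s$ replaced by $g_\ell=\omega_\ell*g$. The remainder is $O(1/k\ell)$ and vanishes on the circle. Each of its derivatives needed in Lemma 3 costs at most a factor $k$. [For the $\beta$ derivative, use $|\partial_\beta\hat g_l|\lesssim1$ and $\ell^{-2}\le k$.] By (18) and Lemma 3 with $\tau=1/k$, the remainder contributes
$$O\big((k\log k)^{1/2}/k\ell\big)=O(\epsilon).$$

Now consider the main part. If $g_\ell(\theta\pm\Delta)\neq0$, both endpoints of the corresponding chord lie on the large arc or within $3\ell$ of it. The whole chord then has $\xi\lesssim\ell$. So, on the support of $\nabla\chi$, the main part is confined to $r\lesssim\ell$, where its size is $O(\ell)$.

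On that set $|X|\lesssim\ell$, and the function $G$ obeys
$$|G|\lesssim\frac\ell r,\qquad|D_\beta G|\lesssim\frac\ell r\Big(\frac1{r_0}+k\ell\Big),\qquad r_0\lesssim r\lesssim\ell .$$
We may therefore use Lemma 3 with the larger value $\tau=k^{-1+\gamma}$. Together with (18), this bounds the contribution by
$$C\ell\,(k^{1-\gamma}\log k)^{1/2}\lesssim\epsilon .$$
This proves (b). ∎

The last step is the reason for Lemma 3 in its full range. With $\tau=1/k$ the two contributions would be of sizes $k^{-\gamma/4}$ and $k^{\gamma/4}$, and no choice of $\ell$ would make both small.

### C. Proof of the theorem

Let $s^+$ be the $m$th normalized sine on $I^+$. Let $E^+=E_{nm}+O(\ell)$ be the energy (1) with $I^+$ in place of $I$. Put $\alpha_i=\int\psi_is^+$.

Take $g=s^+$ in Lemma 5(b) and integrate by parts twice. Since $|\psi_i|$ has period $2\pi/q$, both endpoint terms are covered by Lemma 5(a). We obtain $[(E^+-E_i)\alpha_i]\lesssim\epsilon$.

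Apply this with the centers $E_{nm}\pm2\delta,\ E_{nm}\pm4\delta,\dots$ and sum:
$$\Big\langle\sum_{\delta<|E_i-E_{nm}|\le\log k}|\alpha_i|^2\Big\rangle\lesssim\frac{\epsilon^2}\delta=k^{-\gamma/4}\log^3k . \tag{23}$$

Next take the center $E_{nm}$. For $\theta_0$ at a fixed relative position in $I^+$, let $g$ be the Dirichlet solution, orthogonal to $s^+$, of
$$g''/\sin^2\vartheta+(E_0-E^+)g=\delta_{\theta_0}-s^+(\theta_0)\,s^+ .$$
It satisfies the hypotheses of Lemma 5(b) uniformly in $\theta_0$. The extra term $(E^+-E_i)\int\psi_ig$ has seminorm $O(\delta^{1/2})$, by (15). Thus
$$[\psi(\theta_0)-\alpha\,s^+(\theta_0)]\lesssim\epsilon+\delta^{1/2}.$$
Lemma 5(a) covers the rest of $(0,2\pi/q)$. Integrating over $\theta_0$ and adding Lemma 4 gives
$$\Big\langle\sum_{|E_i-E_{nm}|\le\delta}\big(\|u_i-U_i^{\rm in}\|^2+\|\psi_i-\alpha_is^+\|^2\big)\Big\rangle\lesssim k^{-\gamma/4}\log^4k . \tag{24}$$

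By Markov's inequality, the sums in (23) and (24) are at most $k^{-\gamma/8}$ outside a set of $\beta$ of weight $O(k^{-\gamma/9})$. Fix $\beta$ outside this set.

*There are no other levels in the interval.* For the inner modes, $\hat\omega(\ell\mu)=1+O(\ell k^{1/3})$. Also $\|s^+-s\|\lesssim\ell$. Since $u_i$ is real, its coefficients at $-l$ are the conjugates of those at $l$. Therefore
$$\mathrm{rank}\,\Pi-\dim\mathcal V\le\sum_{|E_i-E_{nm}|\le\delta}\mathrm{dist}(u_i,\mathcal V)^2\lesssim k^{-\gamma/8}+k^{-2/7}\,\mathrm{rank}\,\Pi . \tag{25}$$
It follows that $\mathrm{rank}\,\Pi\le\dim\mathcal V$ and $\|(1-\Pi_{\mathcal V})\Pi\|\lesssim k^{-\gamma/16}$.

*The special levels are present.* Choose $g\in C_c^\infty(I)$, independent of $n$, with $\|g-s\|\le1/100$. Its chords do not enter $\xi>0$. By (7), $\phi^g=O(1/k)$ and $\nabla\phi^g=O(1)$ there.

The function $V_1=\chi\phi^g$ is thus within $1/100+o(1)$ of both $\Psi_{nm}$ and $\chi\phi^{s^+}$. By (13),
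$$(E_i-k^2)(u_i,V_1)=\int_D\chi u_i\,(-\nabla^2-k^2)\overline{\phi^g}-T(\overline{\phi^g}).$$
The right side is a fixed linear functional of $u_i$. On $H_0^1(\Omega)$ it is bounded by $C\sqrt{\log k}\,(\|u\|+\|\nabla u\|/k)$. Hence
$$\sum_i\frac{(E_i-k^2)^2}{1+E_i/k^2}\,|(u_i,V_1)|^2\lesssim\log k .$$
So $V_1$ has weight $o(1)$ at energies more than $\log k$ from $E_{nm}$.

Since $\alpha_i=(u_i,\chi\phi^{s^+})$, the sum in (23) controls the intermediate energies. We conclude that $\|(1-\Pi)\Psi_{nm}\|\le1/10$. The same bound holds for the conjugate state, which is orthogonal to $\Psi_{nm}$ when $q\ge3$. Thus $\Pi$ is injective on $\mathcal V$. The two ranks are equal, and (25) gives
$$\|\Pi-\Pi_{\mathcal V}\|\lesssim k^{-\gamma/16}.$$
For large $k$ this is the bound in the theorem.

*Almost every shape.* Among the admissible $n$ in $[2^N,2^{N+1})$, the fraction for which the conclusion fails has average $O(2^{-N\gamma/9})$. These averages are summable. The fraction therefore tends to zero for almost every $\beta$ with $\varpi(\beta)\ne0$.

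Countably many such arcs cover the part of each curve (8) where $\beta<\pi/q$. Fubini's theorem, and a countable union over $p,q,m$, complete the proof. ∎

## V. SUMMARY

In almost every baseball stadium, each inscribed family of periodic orbits carries sequences of exact eigenstates. Equation (2) gives the wave functions and (1) gives the energies. For a density one set of principal quantum numbers, the admixture of chaotic states tends to zero as a power of the wavenumber.

Two features of the billiard make this possible. It can be opened about its junctions by a motion that shortens no distance and leaves the special orbits in place. The special wave function is also small where that motion begins to act. The other levels consequently sweep past the special one while coupling to it only weakly.

The argument does not identify the exceptional shapes, so it does not decide the question for a prescribed table, such as the one pictured in [1]. It also does not treat the whispering gallery or trapezoid states of that paper.
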